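\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\g}{\mathfrak g}
\newcommand{\sv}{\mathrm{sv}}
\newcommand{\Hsv}{\mathcal H^{\mathrm{sv}}}
\newcommand{\zm}{\zeta^{\mathfrak m}}
\newcommand{\Pm}{P^{\mathfrak m}}
\newcommand{\x}{\mathsf x}
\newcommand{\sa}{\mathsf a}
\newcommand{\sd}{\mathsf d}
\newcommand{\zb}{\overline z}
\newcommand{\db}{\overline\partial}

\begin{document}
\title[Galois conjugates of $\phi^4$ periods]{All single-valued multiple zeta values occur in the coaction on $\phi^4$ periods}
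\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate an exponentially large family of primitive $\phi^4$ graphs in terms of motivic multiple zeta values, and prove that the Galois conjugates of the results span exactly the algebra of single-valued multiple zeta values. It follows that they generate the category of mixed Tate motives over $\Z$. We also prove that the number of distinct $\phi^4$ periods which are multiple zeta values grows at least exponentially with the loop order, as expected by Panzer and Schnetz.
\end{abstract}
\maketitle

\section{Introduction}

Since the computations of Broadhurst and Kreimer \cite{BK} it has been an open problem to decide how much of the theory of multiple zeta values is present in $\phi^4$ theory. Kontsevich \cite{Ko} and Cartier \cite{Ca} suggested that the symmetry group of these numbers should act in quantum field theory, and Panzer and Schnetz \cite{PS} computed this action on several hundred $\phi^4$ periods. The zig-zag theorem of Brown and Schnetz \cite{BS} supplies all odd single zeta values, but these only detect the abelianization of the unipotent motivic Galois group. Here we show that $\phi^4$ periods detect the whole group. As in \cite{BS}, the tools are single-valued multiple polylogarithms and Zagier's formula for $\zeta(2,\ldots,2,3,2,\ldots,2)$.

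\subsection{Statement of the theorems}
A connected graph with $\ell$ loops is \emph{primitive} if it has $2\ell$ edges and every non-empty proper subgraph has more than twice as many edges as loops. It is a \emph{$\phi^4$ graph} if its vertices have degree at most four. Its period is
\begin{equation}\label{period}
P(G)=\int\prod_v\frac{d^4x_v}{\pi^2}\prod_{\text{edges }uv}\frac1{|x_u-x_v|^2},
\end{equation}
where two vertices are held at distance one in $\R^4$ and the others are integrated. For a graph with $\ell$ loops and $2\ell$ edges, \eqref{period} converges if and only if $G$ is primitive \cite{BEK,Census}.

Let $\cH$ be the graded algebra of motivic multiple zeta values, let $\cA=\cH/\zm(2)\cH$, and let $\Delta:\cH\to\cA\otimes\cH$ be the coaction \cite{MTZ}. The \emph{Galois conjugates} of $x\in\cH$ are the elements $(\lambda\otimes\mathrm{id})\Delta x$, where $\lambda$ is a linear form on $\cA$. Let $\Hsv\subset\cH$ be the subalgebra of single-valued multiple zeta values \cite{SV}.

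In \S\ref{sectfamily} we define a class $\cG$ of primitive $\phi^4$ graphs. For $G\in\cG$, the evaluation of \eqref{period} produces an explicit element $\Pm(G)\in\cH$ whose period is $P(G)$. As in the computations of \cite{PS}, it is to this element that the coaction is applied (see \S\ref{sectremarks}).

\begin{thm}\label{main}
The $\Q$-vector space spanned by the Galois conjugates of the elements $\Pm(G)$, for $G\in\cG$, is equal to $\Hsv$.
\end{thm}

On the other side of the tensor product, every multiple zeta value appears.

\begin{cor}\label{faithful}
The smallest subspace $\cA'\subset\cA$ such that $\Delta\Pm(G)\in\cA'\otimes\cH$ for all $G\in\cG$ is $\cA$ itself. Equivalently, the motives of the elements $\Pm(G)$, together with $\Q(1)$, generate the Tannakian category of mixed Tate motives over $\Z$.
\end{cor}

Panzer and Schnetz expected the number of $\phi^4$ periods which are multiple zeta values to grow at least exponentially \cite[\S1.5]{PS}. We prove this for real numbers, and in a stronger form in $\cH$.

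\begin{thm}\label{growth}
\textup{(i)} For all large $\ell$, there are at least $1.03^\ell$ graphs $G\in\cG$ with $\ell$ loops such that the elements $\Pm(G)$ are algebraically independent over $\Q$.

\textup{(ii)} There is a constant $c>1$ such that, for all large $\ell$, the periods $P(G)$ of the graphs $G\in\cG$ with at most $\ell$ loops take at least $c^\ell$ distinct real values.
\end{thm}

\subsection{A family of $\phi^4$ graphs}\label{sectfamily}
Call a non-empty word $w=k_1\cdots k_n$ in the letters $0,1,2$ \emph{reduced} if consecutive letters are distinct.

\begin{defn}\label{defG}
Let $w$ be reduced, and choose a letter $k_0\neq k_1$. Start with a vertex $o$ joined to three \emph{terminals} $t_0,t_1,t_2$, and join the two terminals other than $t_{k_0}$ by an edge. For $j=1,\ldots,n$, perform the following step: join $t_{k_{j-1}}$ to $t_{k_j}$, then join $t_{k_j}$ to a new vertex, which takes over the name $t_{k_j}$. Finally, join $t_{k_n}$ to the other two terminals. Denote the resulting graph by $G_w$.
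\end{defn}

The graph $G_w$ does not depend on $k_0$. It has $n+3$ loops and $2n+6$ edges. The vertex $o$ and the final terminals have degree three, and all other vertices have degree four. Words in only two letters give the zig-zag graphs.

The \emph{completion} of $G_w$ is the $4$-regular graph obtained by joining the four trivalent vertices to a new vertex $\infty$. It contains two triangles without a common edge, one through $o$ and one through $\infty$. If two completed primitive graphs are glued along a triangle, whose edges are then deleted, the result is a completed primitive graph and the periods multiply \cite[\S\S2.4--2.5]{Census}. Hence every product of the numbers $P(G_w)$ is the period of a primitive $\phi^4$ graph. Let $\cG$ be the class of graphs obtained in this way. For such a graph, $\Pm(G)$ is the corresponding product of the elements $\Pm_w$ of the next theorem.

Let $\x_0,\x_1$ be non-commuting letters. Put $\x_2=\x_1-\x_0$ and $\x_w=\x_{k_1}\cdots\x_{k_n}$. A tilde denotes reversal of words.

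\begin{thm}\label{evaluation}
For every reduced word $w$ of length $n$, the graph $G_w$ is primitive, and $P(G_w)$ is the period of the element $\Pm_w\in\Hsv_{2n+3}$ defined by \eqref{Phi} and \eqref{defPm}. Modulo products,
\begin{equation}\label{modprod}
\Pm_w\equiv2(-1)^n\,\zm\big(\widetilde{\x_w}\,(\x_0\x_1-\x_1\x_0)\,\x_w\,\x_0\big).
\end{equation}
\end{thm}

This is essentially due to Schnetz \cite{Graphical}. The graphs $G_w$ are constructible in his sense, and \eqref{modprod} is his formula for the sequential graph of the word $2w2$ (see also \cite{Drummond}). That their periods are multiple zeta values also follows from \cite{Feyn}. We give a proof in \S3 in order to match the graphs with the words and to define $\Pm_w$.

The new ingredient is the following theorem, proved in \S4. Let $\g$ be the motivic Lie algebra. An element $\xi\in\g$ is a linear form on $\cH$ which kills products, and it defines a derivation $\partial_\xi=(\xi\otimes\mathrm{id})\Delta$.

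\begin{thm}\label{detection}
Let $\kappa\in\g$ be non-zero of odd weight $m$, and let $\ell\geq9m+18$. There exist a graph $G_w$ with $\ell$ loops and an element $\eta\in\g$ of weight $2\ell-3-m$ such that $\kappa(\partial_\eta\Pm_w)\neq0$.
\end{thm}

The difficulty is that the words in \eqref{modprod} are almost palindromes, so that their two halves cannot be varied independently. We turn this to our advantage. We insert into a long zig-zag a short pattern which is recognized by $\kappa$. It occurs twice in \eqref{modprod}. A Lie bracket containing $\kappa$ twice removes both copies, and what remains can be reduced to the period of a zig-zag. Theorems \ref{main} and \ref{growth} are proved in \S5 and \S6.

\subsection{Some remarks}\label{sectremarks}
The closest earlier result is due to Portner \cite{Portner}, who showed that every single-valued multiple zeta value is a linear combination of generalized Feynman periods. These allow arbitrary graphs, numerators and powers of the graph polynomial. His theorem concerns the integrals themselves, whereas ours concerns conjugates, but it gives no information on the scalar $\phi^4$ integrals \eqref{period}. For those, the known all-order formulae cover the zig-zags \cite{BS}, two further families modulo products \cite{Graphical}, and their products. These are all polynomials in multiple zeta values of bounded unipotency degree, so they cannot generate all mixed Tate motives over $\Z$.

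No transcendence conjecture is used in this paper. The period conjecture implies that $\Pm(G)$ is the only lift of $P(G)$ to $\cH$, and that it agrees with the motivic period defined by the graph hypersurface \cite{BEK}. We do not prove this agreement. Theorem \ref{main}, corollary \ref{faithful} and theorem \ref{growth}(i) are statements about the explicit lifts $\Pm(G)$. Theorem \ref{growth}(ii) involves no lifts.

The coaction conjecture \cite[Conjecture 1.3]{PS} states that the span of the $\phi^4$ periods is stable under Galois conjugation. By theorem \ref{main}, it implies, together with the period conjecture, that every single-valued multiple zeta value is a linear combination of $\phi^4$ periods. This last statement remains open.

\section{Preliminaries}

\subsection{Reminders on motivic multiple zeta values}
We refer to \cite{MTZ}. The algebra $\cH$ is spanned by the regularized iterated integrals $I(\varepsilon_0;\varepsilon_1,\ldots,\varepsilon_n;\varepsilon_{n+1})$ of the forms $dz/(z-\varepsilon_i)$, where $\varepsilon_i\in\{0,1\}$. They are invariant under exchanging $0$ and $1$, and reversing the sequence multiplies them by $(-1)^n$. We write $\zm(\x_{\varepsilon_1}\cdots\x_{\varepsilon_n})=I(0;\varepsilon_1,\ldots,\varepsilon_n;1)$.

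The algebra $\cA$ is a polynomial algebra. Let $\cL=\cA_{>0}/\cA_{>0}^2$. Its graded dual is $\g$, with bracket
\begin{equation}\label{bracket}
[\xi,\eta]=\eta\circ\partial_\xi-\xi\circ\partial_\eta.
\end{equation}
It is the free Lie algebra on elements $\sigma_M$ of weight $M=3,5,7,\ldots$, which we normalize by $\sigma_M(\zm(M))=-\frac12$.

We use the following results of \cite{SV}. The algebra $\Hsv$ is the image of a graded homomorphism $\sv:\cH\to\cH$, written $\zm(u)\mapsto\zm_{\sv}(u)$, which induces multiplication by $2$ on the odd weight part $\cL_{\mathrm{odd}}$. It is stable under the coaction. It is a polynomial algebra on elements of odd weight, and
\begin{equation}\label{indec}
\Hsv_{>0}/(\Hsv_{>0})^2\overset{\sim}{\longrightarrow}\cL_{\mathrm{odd}}.
\end{equation}
In particular, elements of $\g$ of even weight vanish on $\Hsv$. By \eqref{bracket},
\begin{equation}\label{even}
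\kappa(\partial_\eta x)=[\eta,\kappa](x)\qquad\text{for $x\in\Hsv$, $\kappa\in\g$, and $\eta\in\g$ of even weight.}
\end{equation}

\subsection{Single-valued multiple polylogarithms}
Write $\partial=\partial/\partial z$ and $\db=\partial/\partial\zb$. By \cite{SVP} there is a unique single-valued series $S(z)=\sum_uS_u(z)u$ on $\C\setminus\{0,1\}$, indexed by words in $\x_0,\x_1$, such that $S\sim|z|^{2\x_0}$ at the origin and
\begin{equation}\label{KZ}
\partial S=S\Big(\frac{\x_0}z+\frac{\x_1}{z-1}\Big),\qquad
\db S=\Big(\frac{\x_0}{\zb}+\frac{\mathsf y}{\zb-1}\Big)S
\end{equation}
for a constant series $\mathsf y$. In each of the local coordinates $t=z$, $1-z$, $1/z$, the function $S_u$ is a polynomial in $\log|t|$ with coefficients real analytic at $t=0$. For non-empty $u$, its regularized value at $0$ is zero. Its regularized value at $1$ is the period of $\zm_{\sv}(u)$.

Let $\Hsv\langle\x_0,\x_1\rangle$ be graded by weight plus length. An element $\Phi=\sum\Phi_uu$ defines a function $\Phi(z)=\sum\mathrm{per}(\Phi_u)S_u(z)$.

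\begin{lem}\label{iota}
There is an explicit graded $\Hsv$-linear operator $\iota$ on $\Hsv\langle\x_0,\x_1\rangle$ such that $(\iota\Phi)(z)=\Phi(\zb)$ and $\iota\Phi\equiv\widetilde\Phi$ modulo $\Hsv_{>0}$.
\end{lem}

\begin{proof}
Let $W$ be the regularized value of $S$ at $1$. Then $S\sim W|1-z|^{2\x_1}$ near $1$, so $\mathsf y=W\x_1W^{-1}$. Let $S'$ be obtained from $S$ by substituting $\widetilde{\mathsf y}$ for $\x_1$. By \eqref{KZ}, the coefficients of $\widetilde S(\zb)S'(z)^{-1}$ are antiholomorphic. They are single-valued and of logarithmic growth, hence constant. The behaviour at $0$ gives $\widetilde S(\zb)=S'(z)$. The coefficient of $\widetilde u$ in this identity expresses $S_u(\zb)$ in terms of the $S_v(z)$. Define $\iota(u)$ by the same expression, with $W$ replaced by $\sum\zm_{\sv}(v)v$.
\end{proof}

\subsection{Bond words}
We use a variant of Charlton's block decomposition \cite{Charlton}. Encode a sequence $\varepsilon_0,\ldots,\varepsilon_{n+1}$ by its \emph{bond word} $\beta$ of length $n+1$: write $\sa$ when two consecutive terms differ, and $\sd$ when they agree. The iterated integral depends only on $\beta$ and is denoted by $I(\beta)$. The \emph{degree} of $\beta$ is the number of letters $\sd$. Let $\langle\ ,\ \rangle$ be the pairing on $\Q\langle\sa,\sd\rangle$ for which words are orthonormal.

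For $\xi\in\g_m$, put
$$\xi^\flat=\sum_{|\beta|=m+1}\xi(I(\beta))\,\beta.$$
For $f\in\Q\langle\sa,\sd\rangle$, let $\delta_f$ be the derivation $\sa\mapsto f$, $\sd\mapsto0$. Goncharov's formula for the infinitesimal coaction \cite{Go,MTZ} reads
$$\partial_\xi I(\beta)=\sum_{\beta=\beta'\gamma\beta''}\xi(I(\gamma))\,I(\beta'\sa\beta'').$$
Therefore
\begin{equation}\label{Ihara}
[\xi,\eta]^\flat=\{\xi^\flat,\eta^\flat\},\qquad\text{where }\{f,g\}=\delta_fg-\delta_gf.
\end{equation}
This bracket is homogeneous for the degree. Square brackets of bond words will always denote commutators.

Words of degree zero give multiples of powers of $\zm(2)$, so they do not occur in $\xi^\flat$. In degree one we have Zagier's theorem \cite{Zagier}, in its motivic form \cite[Theorem 4.3]{MTZ}, and the formula for $\zm_1(2,\ldots,2)$ in \cite[\S3]{MTZ}. For $i$ even, $j$ odd and $M=i+j\geq3$, they give
$$I(\sa^i\sd\sa^j)=-I(\sa^j\sd\sa^i)\equiv2\Big[\binom{M-1}i-(1-2^{1-M})\binom{M-1}j\Big]\zm(M)$$
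modulo products. Hence the part of degree one of $\sigma_M^\flat$ is
\begin{equation}\label{sM}
s_M=[\sa,R_M],\qquad R_M=\sum_{i=0}^{M-1}r_i\,\sa^i\sd\sa^{M-1-i},
\end{equation}
where $r_i=r_i(M)$ equals $\binom{M-1}i$ for even $i$, and $(1-2^{1-M})\binom{M-1}i$ for odd $i$.

Keilthy deduced from \cite{MTZ} that the elements $s_M$ freely generate a Lie algebra for the bracket $\{\ ,\ \}$ \cite[\S3]{Keilthy}. The next lemma is also contained in his work, in a different notation.

\begin{lem}\label{leading}
Let $\xi\in\g$ be non-zero of odd weight $m$. Let $r$ be the lowest degree occurring in $\xi$ as a Lie polynomial in the $\sigma_M$. Then
$$\xi^\flat=[\sa,R_\xi]+(\text{terms of degree}>r),$$
where $R_\xi$ is non-zero, of length $m$ and degree $r$. The element $\rho_\xi=[R_\xi,\sd]$ is non-zero and satisfies $\widetilde{\rho_\xi}=-\rho_\xi$.
\end{lem}

\begin{proof}
By \eqref{Ihara}, $\xi^\flat$ has no terms of degree less than $r$, and its part of degree $r$ is a non-trivial Lie polynomial in the $s_M$. It is non-zero by freeness. If $f=[\sa,R]$ and $g=[\sa,R']$, then
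$$\{f,g\}=\big[\sa,\,[R,R']+\delta_fR'-\delta_gR\big],$$
so this part has the stated form. Since $m$ is odd, $\xi^\flat$ changes sign under reversal. The centralizer of a letter consists of the polynomials in that letter, and $0<r<m$. Thus $\widetilde{R_\xi}=R_\xi$ and $\rho_\xi\neq0$.
\end{proof}

Let $E_\xi$ be the derivation $\sa\mapsto0$, $\sd\mapsto\rho_\xi$. Checking on the two letters gives
\begin{equation}\label{gauge}
\delta_{[\sa,R_\xi]}f=E_\xi f+[f,R_\xi].
\end{equation}

\section{Proof of theorem \ref{evaluation}}

\subsection{Reduction to the upper half-plane}
Let $\HH$ be the upper half-plane, and put
$$\omega_0=\frac1z,\qquad\omega_1=\frac1{z-1},\qquad\omega_2=\omega_1-\omega_0=\frac1{z(z-1)}.$$
Define three integral operators by
\begin{equation}\label{Tk}
(T_k\varphi)(z)=\frac1\pi\int_\HH\log\Big|\frac{z-\overline v}{z-v}\Big|^2\,\varphi(v)\,|\omega_k(v)|^2\,d^2v.
\end{equation}
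The kernel is the Dirichlet Green function of $-\partial\db$ on $\HH$. Let $D$ be the Bloch--Wigner dilogarithm. Set $\varphi_0=4iD$ and $\varphi_j=T_{k_j}\varphi_{j-1}$.

\begin{lem}\label{halfplane}
We have
\begin{equation}\label{Pint}
P(G_w)=-\frac1\pi\int_\HH(z-\zb)\,\varphi_n(z)\,|\omega_2(z)|^2\,d^2z.
\end{equation}
\end{lem}

\begin{proof}
Up to constant factors, all integrands are positive, so we may integrate in any order. Consider the graph obtained after step $j$ of definition \ref{defG}, and integrate over all its vertices except the terminals. Multiply by the squared distance between the two terminals other than $t_{k_j}$, and call the result $F_j(t_0,t_1,t_2)$. Then $F_0$ is the integral of a star with three edges. For $j\geq1$, write $k=k_j$ and let $(a,b,k)$ be a cyclic permutation of $(0,1,2)$. Since $k_{j-1}\in\{a,b\}$, the construction gives
\begin{equation}\label{Frec}
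F_j=|t_a-t_b|^2\int\frac{d^4y}{\pi^2}\,\frac{F_{j-1}|_{t_k=y}}{|y-t_0|^2|y-t_1|^2|y-t_2|^2}.
\end{equation}

The function $F_j$ is invariant under isometries and homogeneous of degree $-2$. For a positively oriented triangle $t_0,t_1,t_2$ in a plane $\C\subset\R^4$ we may therefore write
$$F_j=\frac{f_j(z)}{(z-\zb)|t_1-t_0|^2},\qquad z=\frac{t_2-t_0}{t_1-t_0}\in\HH.$$
The classical evaluation of the star is $f_0=4iD$ (see \cite{Graphical}). The denominator is $4i$ times the area of the triangle, so it is invariant under cyclic permutations. We may thus compute \eqref{Frec} at $(t_a,t_b,t_k)=(0,1,z')$, where $z'$ is the image of $z$ under an automorphism of $\HH$.

Write $y=(\mathrm{Re}\,v,\,\nu\,\mathrm{Im}\,v)$, with $v\in\HH$ and $\nu\in S^2$. Then $d^4y=(\mathrm{Im}\,v)^2d^2v\,d\nu$, and
$$\int_{S^2}\frac{d\nu}{|y-z'|^2}=\frac\pi{\mathrm{Im}\,v\ \mathrm{Im}\,z'}\log\Big|\frac{z'-\overline v}{z'-v}\Big|^2.$$
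Hence, in the coordinate $z'$, the passage from $f_{j-1}$ to $f_j$ is given by $T_2$. The form $\omega_2(z')dz'$ is characterized up to sign by having simple poles, with residues $\pm1$, at the two points where $t_k$ meets another terminal. In the coordinate $z$ it is therefore $\pm\omega_k(z)dz$. The Green function is conformally invariant, so $f_j=T_kf_{j-1}$ and $f_j=\varphi_j$.

The last two edges give
$$P(G_w)=\int\frac{d^4y}{\pi^2}\frac{F_n(0,1,y)}{|y|^2|y-1|^2},$$
and integration over $\nu$ yields \eqref{Pint}.
\end{proof}

\subsection{Single-valued solutions}
Define elements of $\Hsv\langle\x_0,\x_1\rangle$ by
\begin{equation}\label{Phi}
\Phi_0=\x_0\x_1-\x_1\x_0,\qquad
\Phi_j=-\tfrac12(1-\iota)\Big(\iota\big((\iota\Phi_{j-1})\,\x_{k_j}\big)\,\x_{k_j}\Big).
\end{equation}
Then $\Phi_j$ has weight $2j+2$. By lemma \ref{iota} and induction,
\begin{equation}\label{top}
\Phi_n\equiv(-1)^n\,\widetilde{\x_w}\,(\x_0\x_1-\x_1\x_0)\,\x_w\pmod{\Hsv_{>0}}.
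\end{equation}

\begin{lem}
We have $\Phi_j(z)=\varphi_j(z)$ on $\HH$.
\end{lem}

\begin{proof}
For $j=0$ this is the identity $S_{\x_0\x_1}-S_{\x_1\x_0}=4iD$. By \eqref{KZ} and lemma \ref{iota}, the function $\Phi_j(z)$ changes sign under $z\mapsto\zb$ and satisfies
$$-\partial\db\,\Phi_j(z)=|\omega_{k_j}(z)|^2\,\Phi_{j-1}(z).$$
Antisymmetry forces $\Phi_j$ to vanish on $\R\setminus\{0,1\}$. It also kills the leading polynomial in $\log|t|$ at each puncture, so that $\Phi_j=O(|t|\,|\log|t||^{2j+2})$ there. Thus $\Phi_j$ is continuous on the closure of $\HH$ in the Riemann sphere and zero on its boundary, and its Laplacian in the disc model lies in $L^{3/2}$. It is therefore the Green potential \eqref{Tk} of $\Phi_{j-1}$.
\end{proof}

\subsection{The last integration}
The same estimates show that \eqref{Pint} converges, so $G_w$ is primitive. Extend $\varphi_n$ to $\C$ by the previous lemma, and let $\psi=(\Phi_n\x_0)(z)$. Then $\partial\psi=\varphi_n/z$. It follows that $\psi$ is continuous at $0$ and $1$, and $\psi(0)=0$. We have
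$$(z-\zb)|\omega_2|^2=\frac1{z(\zb-1)}-\frac1{\zb(z-1)}.$$
By antisymmetry the two terms contribute equally to the integral over $\C$, and $\int_\C\varphi_n|z|^{-2}d^2z=0$. Therefore
$$P(G_w)=-\frac1\pi\int_\C\partial\psi\,\Big(\frac1{\zb-1}-\frac1{\zb}\Big)d^2z=\psi(1),$$
where the last step is Stokes' theorem. There is no contribution from infinity because $\psi$ has logarithmic growth. Writing $\Phi_n=\sum_u\Phi_{n,u}u$, we define
\begin{equation}\label{defPm}
\Pm_w=\sum_u\Phi_{n,u}\,\zm_{\sv}(u\x_0)\in\Hsv_{2n+3}.
\end{equation}
Its period is $\psi(1)$. Equation \eqref{modprod} follows from \eqref{top}, since $\sv$ is multiplication by $2$ on $\cL_{\mathrm{odd}}$. This proves theorem \ref{evaluation}.

\section{Proof of theorem \ref{detection}}

\subsection{Periods as bond words}
For $Y\in\Q\langle\sa,\sd\rangle$, put
$$\Theta_Y=\sa\,\widetilde Y\,(\sd\sa\sa-\sa\sa\sd)\,Y\,\sa\sa.$$

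\begin{lem}\label{dictionary}
Let $Y$ be any product of the elements
\begin{equation}\label{factors}
\sa,\qquad\sd\sa-\sa\sd,\qquad\sd\sd-\sa\sa,
\end{equation}
of total length $n-1$. There is a reduced word $w$ of length $n$ such that $\Pm_w\equiv\pm2I(\Theta_Y)$ modulo products.
\end{lem}

\begin{proof}
Build $w$ from right to left, starting with the letter $1$ and reading the factors of $Y$ from right to left. If the current first letter is $\varepsilon\in\{0,1\}$, the three factors \eqref{factors} prefix the strings $(1-\varepsilon)$, $(1-\varepsilon,2)$ and $(\varepsilon,2)$ respectively. The resulting word is reduced. On expanding $\x_2=\x_1-\x_0$, the bond words of $\x_w$ add up to $\pm Y$.

In \eqref{modprod}, the element $\x_0\x_1-\x_1\x_0$ stands between two equal letters, which gives $\pm(\sd\sa\sa-\sa\sa\sd)$. Including its endpoints, the sequence begins with $0,1$ and ends with $1,0,1$. This gives the outer letters of $\Theta_Y$.
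\end{proof}

The zig-zags correspond to $Y=\sa^{q-1}$. For $N=2q+3$, equation \eqref{sM} and the symmetry $r_q(N)=r_{q+2}(N)$ give
\begin{equation}\label{zq}
z_q:=\big\langle s_N,\ \sa^q\sd\sa^{q+3}-\sa^{q+2}\sd\sa^{q+1}\big\rangle=r_{q-1}(N)-r_{q+1}(N)\neq0.
\end{equation}
The number $4|z_q|\zeta(N)$ is the zig-zag period of \cite{BS}. For $q=1,2$ it equals $20\zeta(5)$ and $\frac{441}8\zeta(7)$.

\subsection{Choice of the word}\label{sectchoice}
Let $\kappa\in\g$ be non-zero of odd weight $m$. Let $r$ and $\rho=\rho_\kappa$ be as in lemma \ref{leading}. Define the \emph{height} of a bond word to be the sum of the positions of its letters $\sd$. Fix a word $u$ of length $m+1$ and degree $r+1$ such that
\begin{equation}\label{height}
\text{no word occurring in $\rho$ has greater height than $u$.}
\end{equation}

The word $u\sa$ factorizes uniquely into the strings $\sa$, $\sd\sa$, $\sd\sd$. Replace these by the corresponding elements \eqref{factors}, and call the product $X$. Then
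\begin{equation}\label{X}
X=u\sa+(\text{words of degree $r+1$ and greater height})+(\text{lower degree}).
\end{equation}
Choose integers
$$M\in\{2m+3,\,2m+5\},\qquad p=M-3,\qquad q\geq2m+2M,\qquad N=2q+3,$$
and set $Y=\sa^pX\sa^q$. Thus
\begin{equation}\label{Theta}
\Theta_Y=\sa^{q+1}\,\widetilde X\,\sa^p\,(\sd\sa\sa-\sa\sa\sd)\,\sa^p\,X\,\sa^{q+2}.
\end{equation}
The graph given by lemma \ref{dictionary} has $q+M+m+3$ loops. For either value of $M$, this can be any integer $\ell\geq9m+18$.

Let
$$c_k=\big\langle\sa^{p+k}\rho\,\sa^{p+1-k},\ \sa^pX\sa^p\big\rangle.$$
This is the pairing of $X$ with a copy of $\rho$ shifted by $k$ places, both being padded with letters $\sa$. It vanishes unless $-m\leq k\leq m+1$, and does not depend on the amount of padding. For $k\leq0$, a word of $\rho$ which matches a word $X'$ of $X$ has height equal to that of $X'$ plus $|k|(r+1)$. By \eqref{height} and \eqref{X},
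\begin{equation}\label{ck}
c_k=0\quad\text{for }k<0,\qquad c_0=\langle\rho,u\rangle.
\end{equation}

\begin{prop}\label{key}
Let $\alpha=[\kappa,[\kappa,[\sigma_M,[\sigma_M,\sigma_N]]]]$, and write $r_i=r_i(M)$. Then
\begin{equation}\label{keyeq}
\alpha(I(\Theta_Y))=2\,c_0\,\big(2r_2^2\,c_0+r_1(r_1+r_2)\,c_1\big)\,z_q.
\end{equation}
\end{prop}

The proof occupies the next three subsections. We write $E=E_{\sigma_M}$.

\subsection{The ends of the word}

\begin{lem}\label{ends}
We have $\alpha(I(\Theta_Y))=\langle E_\kappa^2E^2s_N,\Theta_Y\rangle$.
\end{lem}

\begin{proof}
The words in $\Theta_Y$ have degree at most $2r+3$. By \eqref{Ihara} and lemma \ref{leading}, we may therefore replace each of the five entries of $\alpha$ by its part of lowest degree.

Let $J_h$ be the span of the words with a $\sd$ among their first $h$ or last $h$ letters. Let $\xi$ be $\kappa$ or $\sigma_M$, of weight $\mu$, and let $g=[\sa,R_\xi]$. Every word of $R_\xi$ contains a $\sd$, so $[f,R_\xi]$ and $\delta_fg$ lie in $J_\mu$ for all $f$. By \eqref{gauge},
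$$\{g,f\}\equiv E_\xi f\pmod{J_\mu}.$$
Moreover $E_\xi J_h\subset J_{h+\mu}$. Hence the part of $\alpha^\flat$ of degree $2r+3$ is congruent to $E_\kappa^2E^2s_N$ modulo $J_{2m+2M}$. This space is orthogonal to \eqref{Theta}, since $q\geq2m+2M$.
\end{proof}

\subsection{The two copies of the pattern}

\begin{lem}\label{copies}
If $f$ is homogeneous of degree three, then
$$\langle E_\kappa^2f,\Theta_Y\rangle=-2\sum_{k,l\geq0}c_kc_l\,\langle f,\Theta_{k,l}\rangle,$$
where
$$\Theta_{k,l}=\sa^{q+2-k}\,\sd\,\sa^{p+k}\,(\sd\sa\sa-\sa\sa\sd)\,\sa^{p+l}\,\sd\,\sa^{q+3-l}.$$
\end{lem}

\begin{proof}
The operator $E_\kappa^2$ either replaces two of the three letters $\sd$ by $\rho$, with a factor $2$, or replaces one of them by $E_\kappa\rho$. In either case, the three letters become three strings of length at most $2m+1$, each containing a $\sd$.

In a word of degree $2r+3$ in \eqref{Theta}, the letters $\sd$ form three groups, of sizes $r+1$, $1$, $r+1$. The groups are separated by at least $p\geq2m$ letters $\sa$. None of the three strings can meet two groups, so each accounts for exactly one group. Hence only the terms in which the first and last $\sd$ are replaced by $\rho$ contribute.

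For these terms the pairing factorizes at the middle $\sd$. A copy of $\rho$ shifted by $l$ places against $X$ contributes $c_l$. Since $\widetilde\rho=-\rho$, the mirror image of a shift by $k$ places contributes $-c_k$ against $\widetilde X$. Now apply \eqref{ck}.
\end{proof}

\subsection{The central part}
It remains to pair $E^2s_N$ with $\Theta_{k,l}$. This no longer involves $\kappa$, and only requires Zagier's formula.

\begin{lem}\label{centre}
Let $k,l\geq0$. Then $\langle E^2s_N,\Theta_{k,l}\rangle=0$ if $k+l\geq2$, and
$$\langle E^2s_N,\Theta_{0,0}\rangle=-2r_2^2\,z_q,\qquad
\langle E^2s_N,\Theta_{0,1}+\Theta_{1,0}\rangle=-r_1(r_1+r_2)\,z_q.$$
\end{lem}

\begin{proof}
Represent the word $\sa^{i_0}\sd\sa^{i_1}\cdots\sd\sa^{i_e}$ by the commutative monomial $y_0^{i_0}\cdots y_e^{i_e}$. Then $R_M$ becomes a symmetric polynomial in two variables. Put
$$R_{ab}=\sum_ir_i\,y_a^i\,y_b^{M-1-i},$$
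and note that $r_0=1$. The element $E\sd=[R_M,\sd]$ is represented by $R_{01}-R_{12}$. Replacing each of its two letters $\sd$ in turn, we see that $E^2\sd$ is represented by
$$\Xi=(R_{02}-R_{23})(R_{01}-R_{12})+(R_{01}-R_{13})(R_{12}-R_{23}),$$
and $E^2s_N$ by $s_N(y_0,y_3)\,\Xi$.

The polynomial $\Xi$ is homogeneous of degree $2M-2$. Modulo terms of degree at least three in $y_0,y_3$,
\begin{equation}\label{Xi}
\Xi\equiv r_1(y_0-y_3)Q_1+r_2(y_0^2-y_3^2)Q_2+r_1^2(y_0-y_3)^2(y_1y_2)^{M-2},
\end{equation}
where
$$Q_i=y_2^{M-1-i}(y_1^{M-1}-R_{12})+y_1^{M-1-i}(R_{12}-y_2^{M-1}).$$
The $Q_i$ are antisymmetric in $y_1,y_2$. Denote by $[i,j]$ the coefficient of $y_1^iy_2^j$. Since $p=M-3$ and $y_1$ divides $R_{12}-y_2^{M-1}$, we find
$$[p,p+2]\,Q_2=-r_2,\qquad[p,p+3]\,Q_1=-r_2,\qquad[p+1,p+2]\,Q_1=-r_1.$$

By definition, $\langle E^2s_N,\Theta_{k,l}\rangle$ is the coefficient of $y_0^{q+2-k}y_3^{q+3-l}$ in $s_N(y_0,y_3)\,\Xi_{k,l}$, where
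$$\Xi_{k,l}=\big([p+k,p+l+2]-[p+k+2,p+l]\big)\,\Xi.$$
This has degree $2-k-l$ in $y_0,y_3$. By \eqref{Xi} it vanishes for $k+l\geq2$, and
$$\Xi_{0,0}=-2r_2^2(y_0^2-y_3^2),\qquad\Xi_{0,1}=\Xi_{1,0}=-r_1(r_1+r_2)(y_0-y_3).$$
Let $s_{i,j}=\langle s_N,\sa^i\sd\sa^j\rangle$. The first expression contributes $-2r_2^2$ times $s_{q,q+3}-s_{q+2,q+1}=z_q$. The other two together contribute $-r_1(r_1+r_2)$ times
$$(s_{q+1,q+2}-s_{q+2,q+1})+(s_{q,q+3}-s_{q+1,q+2})=z_q,$$
as required.
\end{proof}

Proposition \ref{key} follows by combining lemmas \ref{ends}, \ref{copies} and \ref{centre}.

\subsection{Non-vanishing}

\begin{lem}\label{twoM}
If $c_0\neq0$, then \eqref{keyeq} is non-zero for at least one of the two values of $M$.
\end{lem}

\begin{proof}
The numbers $c_0,c_1$ do not depend on $M$. By \eqref{zq}, the expression \eqref{keyeq} vanishes only if $2c_0+\tau(1+\tau)c_1=0$, where
$$\tau=\frac{r_1}{r_2}=\frac{2(1-2^{1-M})}{M-2}.$$
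This number is positive and strictly decreasing for $M\geq5$.
\end{proof}

Take $u$ to be a word of maximal height in $\rho$, so that $c_0\neq0$. Choose $M$ by lemma \ref{twoM}, and choose $q$ so that the graph $G_w$ of lemma \ref{dictionary} has $\ell$ loops. Then $\alpha(\Pm_w)\neq0$. Now $\alpha=[\kappa,\eta]$, where
$$\eta=[\kappa,[\sigma_M,[\sigma_M,\sigma_N]]]$$
has even weight $2\ell-3-m$. By \eqref{even}, $\kappa(\partial_\eta\Pm_w)=-\alpha(\Pm_w)\neq0$. This proves theorem \ref{detection}.

\section{Proof of the main theorem}

Let $\mathcal C$ be the span of the Galois conjugates of all products of the elements $\Pm_w$. Since $\Hsv$ is an algebra stable under the coaction, $\Q\subset\mathcal C\subset\Hsv$.

For odd $m$ and $\ell\geq9m+18$, let $\mathcal C_{m,\ell}\subset\Hsv_m$ be the span of the elements $\partial_\eta\Pm_w$, where $G_w$ has $\ell$ loops and $\eta$ has weight $2\ell-3-m$. By theorem \ref{detection}, no non-zero linear form on $\cL_m$ vanishes on $\mathcal C_{m,\ell}$. Hence
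\begin{equation}\label{onto}
\mathcal C_{m,\ell}\longrightarrow\cL_m\quad\text{is surjective.}
\end{equation}

\begin{lem}\label{products}
For all odd $m_1,\ldots,m_k\geq3$ there exist $\ell_j\geq9m_j+18$ such that $\mathcal C_{m_1,\ell_1}\cdots\mathcal C_{m_k,\ell_k}\subset\mathcal C$.
\end{lem}

\begin{proof}
Choose the $\ell_j$ successively so that $2\ell_j-3-m_j$ exceeds every $m_i$, and exceeds $2\ell_i-3$ for $i<j$. Let $P_j=\Pm_{w_j}$ have weight $2\ell_j-3$, and let $\eta_j$ have weight $2\ell_j-3-m_j$. The derivation $\partial_{\eta_j}$ kills all elements of smaller weight than $\eta_j$. In particular it kills $P_i$ for $i<j$, and $\partial_{\eta_i}P_i$ for $i>j$. By the Leibniz rule,
$$\partial_{\eta_1}\cdots\partial_{\eta_k}(P_1\cdots P_k)=(\partial_{\eta_1}P_1)\cdots(\partial_{\eta_k}P_k).$$
The left-hand side lies in $\mathcal C$.
\end{proof}

Let $\mathcal I=\Hsv_{>0}$. By \eqref{indec}, \eqref{onto} and lemma \ref{products}, we have $\mathcal I^k\subset\mathcal C+\mathcal I^{k+1}$ for all $k\geq1$, compatibly with the weight. In a given weight, $\mathcal I^k$ vanishes for large $k$. Thus $\mathcal I\subset\mathcal C$, which proves theorem \ref{main}.

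\begin{proof}[Proof of corollary \ref{faithful}]
By theorem \ref{main} and coassociativity, $\cA'$ is the smallest subspace such that $\Delta\Hsv\subset\cA'\otimes\Hsv$. It is a graded subcoalgebra. It is also an algebra. Indeed, $\cA'$ is spanned by the functions $g\mapsto\lambda(gx)$ on the group $U=\mathrm{Spec}\,\cA$, where $x\in\Hsv$ and $\lambda$ is a linear form on $\Hsv$. We check directly that these span all of $\cA$.

Let $\mathfrak n$ be the kernel of the action of $\g$ on $\Hsv$. It is a graded ideal, and it has no elements of odd weight by \eqref{indec}. Hence $[\sigma_3,\mathfrak n]=0$, and $\mathfrak n=0$ because $\g$ is free. To pass from $\g$ to its enveloping algebra $\mathcal U=\Q\langle\sigma_3,\sigma_5,\ldots\rangle$, which is the graded dual of $\cA$, we use the description of the action in \cite[\S3]{SV}. The image of $\Hsv$ in $\cA$ consists of the functions of $g\,\overline g^{\,-1}$, where the bar is the automorphism $\sigma_M\mapsto-\sigma_M$. Thus $\cA'$ contains all functions
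$$g\longmapsto f\big(g\,h\,\overline h^{\,-1}\,\overline g^{\,-1}\big),\qquad f\in\cA,\ h\in U(\Q).$$
View $g$ as a group-like series in the $\sigma_M$. Given a word $v$ in these letters, choose $\sigma_N$ not occurring in $v$, put $h=\exp(\sigma_N/2)$, and let $f$ be the coefficient of $v\sigma_N$. The difference of the functions attached to $h$ and to $1$ is the coefficient of $v\sigma_N$ in $g\,\sigma_N\,\overline g^{\,-1}$, which is the coefficient of $v$ in $g$. These coefficients span $\cA$, so $\cA'=\cA$. The second formulation follows by Tannaka duality, since $U$ is the unipotent radical of the Galois group of mixed Tate motives over $\Z$ \cite{MTZ}.
\end{proof}

\section{Proof of theorem \ref{growth}}

\subsection{Algebraic independence}
Let $m$ be the largest odd integer with $9m+18\leq\ell$. Let $V\subset\g_m$ be the space of Lie polynomials of degree $r$ in the $\sigma_M$, where $r$ is chosen so that $d=\dim V$ is maximal. Then $d\geq\frac3m\dim\g_m$. The map $\kappa\mapsto\rho_\kappa$ is linear and injective on $V$.

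Choose a total order on bond words of length $m+1$ which refines the height. By Gaussian elimination, $V$ has a basis $\kappa_1,\ldots,\kappa_d$ such that the largest words $u_i$ of the $\rho_{\kappa_i}$ satisfy $u_1<\cdots<u_d$. Apply \S\ref{sectchoice} to each pair $(\kappa_i,u_i)$. By lemma \ref{twoM}, one of the two values of $M$ makes \eqref{keyeq} non-zero for at least $d/2$ indices $i$. Fix this $M$ and retain only these indices. We obtain graphs $G_{w_i}$ with $\ell$ loops and elements $\alpha_i\in\g$ with $\alpha_i(\Pm_{w_i})\neq0$.

For $j<i$, the pair $(\kappa_j,u_i)$ satisfies \eqref{height} and has $c_0=0$. Proposition \ref{key} gives $\alpha_j(\Pm_{w_i})=0$. The matrix $\alpha_j(\Pm_{w_i})$ is therefore triangular and invertible. The elements $\Pm_{w_i}$ are linearly independent in $\cL$, hence algebraically independent.

By Witt's formula, $\dim\g_m\sim\theta^m/m$, where $\theta=1.3247\ldots$ is the real root of $\theta^3=\theta+1$. Since $\theta^{1/9}>1.03$, part (i) follows.

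\subsection{Two compact operators}
For part (ii) we argue analytically. Let $\mathfrak h$ be the completion of the real space $C_c^\infty(\HH)$ for the Dirichlet product $(f,g)=-\int f\,\partial\db g\,d^2z$. We have
$$(T_kf,g)=\int_\HH fg\,|\omega_k|^2d^2z.$$
Since $|\omega_k|\leq2/\mathrm{Im}\,z$, Hardy's inequality shows that $T_k$ is bounded on $\mathfrak h$. It is self-adjoint, positive and injective. The function $e=4D$ lies in $\mathfrak h$, is positive, and satisfies $-\partial\db e=2\,\mathrm{Im}(z)|\omega_2|^2$. So \eqref{Pint} becomes
\begin{equation}\label{Gram}
\pi P(G_w)=(e,T_{k_n}\cdots T_{k_1}e).
\end{equation}
Put
$$K=T_1T_0T_2T_0T_1,\qquad A=K^{1/2}T_0K^{1/2},\qquad B=K^{1/2}T_2K^{1/2},\qquad e'=K^{1/2}e.$$
The operators $K,A,B$ are positive and injective. If $\Pi$ is a product of $j$ factors $A$ or $B$, then \eqref{Gram} shows that $(e',\Pi e')=\pi P(G_w)$ for a reduced word $w$ of length $6j+5$.

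\begin{lem}\label{PF}
The operator $A$ is compact and its largest eigenvalue is simple. A corresponding eigenvector $v$ satisfies $(e',v)\neq0$, and $Bv$ is not a multiple of $v$.
\end{lem}

\begin{proof}
Identify $\HH$ with a disc, and let $\chi$ be smooth on its closure. By Rellich's theorem, multiplication by $\chi$ is self-adjoint on $\mathfrak h$ modulo compact operators. Since $T_k\chi=\chi^*T_k$, it commutes with $T_k$ modulo compact operators. If $\chi$ vanishes near the two poles of $\omega_kdz$, then $T_k\chi$ is compact, again by Rellich's theorem. The three forms have no common pole, so we can write $1=\chi_0+\chi_1+\chi_2$ with every $T_k\chi_k$ compact. Hence $T_1T_0T_2$, $K$ and $A$ are compact.

Let $J:\mathfrak h\to L^2(\HH,|\omega_0|^2d^2z)$ be the inclusion, so that $T_0=J^*J$. Then $A$ has the same non-zero eigenvalues, with multiplicities, as $JKJ^*$. The latter has a strictly positive integral kernel by \eqref{Tk}. By Jentzsch's theorem its largest eigenvalue is simple, with a positive eigenfunction $h$. We may take $v=K^{1/2}J^*h$, and then $(e',v)=\int h\,(Ke)\,|\omega_0|^2d^2z>0$.

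If $Bv$ were a multiple of $v$, then $(T_2-\lambda T_0)K^{1/2}v=0$ for some $\lambda$. The function $|\omega_2|^2-\lambda|\omega_0|^2$ is non-zero almost everywhere, so $v=0$, a contradiction.
\end{proof}

\subsection{Distinct values}
We use a standard argument with invariant cones. Replace $\mathfrak h$ by the closed span of the vectors $\Pi e'$. It is stable under $A$ and $B$. It contains $v$, which is a limit of multiples of $A^ne'$.

Let $\mathrm{pr}$ be the orthogonal projection onto the sum $F$ of the eigenspaces of $A$ whose eigenvalues exceed a small positive threshold. Then $F$ is finite-dimensional. By lemma \ref{PF} we may choose the threshold so that $\mathrm{pr}(v)$ and $\mathrm{pr}(Bv)$ are linearly independent. Put
$$C_t=\{x:\ \|x-\mathrm{pr}\,x\|\leq t\,\|\mathrm{pr}\,x\|\}.$$
Let $\Omega$ be the set of non-zero vectors making a sufficiently small angle with the line $\R v$. For small $\epsilon>0$ and large $t$, the following hold.
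\begin{itemize}
\item[(a)] $BC_\epsilon\subset C_t$, because the compression of $B$ to $F$ is invertible.
\item[(b)] For $x,x'\in\Omega$, the vectors $x$ and $Bx'$ are linearly independent and span a plane contained in $C_t$.
\end{itemize}
Since $(v,Bv)>0$ and $(v,e')\neq0$, we have for large $L$
$$A^LC_t\subset C_\epsilon,\qquad A^L\Omega\subset\Omega,\qquad A^LB\Omega\subset\Omega,\qquad A^Le'\in\Omega.$$
Thus the injective operators $A_0=A^L$ and $A_1=A^LB$ preserve both $C_\epsilon$ and $\Omega$.

For $\mathbf i\in\{0,1\}^n$, put $x_{\mathbf i}=A_{i_n}\cdots A_{i_1}A^Le'$. Suppose that $\mathbf i\neq\mathbf i'$, and consider the last place where they differ. Up to sign, $x_{\mathbf i}-x_{\mathbf i'}$ is the image of $A^L(x-Bx')$ under a product of the operators $A_0,A_1$, for some $x,x'\in\Omega$. By (b), it is a non-zero element of $C_\epsilon$.

Approximating an orthonormal basis of $F$, we find finitely many products $\Pi_1,\ldots,\Pi_k$, independent of $n$, such that no non-zero element of $C_\epsilon$ is orthogonal to all the $\Pi_je'$. The $2^n$ tuples
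$$\big((\Pi_1e',x_{\mathbf i}),\ldots,(\Pi_ke',x_{\mathbf i})\big)$$
are therefore distinct, so one coordinate takes at least $2^{n/k}$ values. Each value is $\pi$ times the period of a graph $G_w$ with $O(n)$ loops. This proves part (ii), and completes the proof of theorem \ref{growth}.

\begin{thebibliography}{99}
\bibitem{BEK} S. Bloch, H. Esnault, D. Kreimer, \emph{On motives associated to graph polynomials}, Comm. Math. Phys. 267 (2006).
\bibitem{BK} D. Broadhurst, D. Kreimer, \emph{Knots and numbers in $\phi^4$ theory to 7 loops and beyond}, Int. J. Mod. Phys. C 6 (1995).
\bibitem{SVP} F. Brown, \emph{Polylogarithmes multiples uniformes en une variable}, C. R. Math. Acad. Sci. Paris 338 (2004).
\bibitem{Feyn} F. Brown, \emph{On the periods of some Feynman integrals}, arXiv:0910.0114.
\bibitem{MTZ} F. Brown, \emph{Mixed Tate motives over $\Z$}, Ann. of Math. 175 (2012).
\bibitem{SV} F. Brown, \emph{Single-valued motivic periods and multiple zeta values}, Forum Math. Sigma 2 (2014), arXiv:1309.5309.
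\bibitem{BS} F. Brown, O. Schnetz, \emph{Proof of the zig-zag conjecture}, arXiv:1208.1890.
\bibitem{Ca} P. Cartier, \emph{A mad day's work: from Grothendieck to Connes and Kontsevich}, Bull. Amer. Math. Soc. 38 (2001).
\bibitem{Charlton} S. Charlton, \emph{The alternating block decomposition of iterated integrals and cyclic insertion on multiple zeta values}, Q. J. Math. 72 (2021).
\bibitem{Drummond} J. Drummond, \emph{Generalised ladders and single-valued polylogarithms}, JHEP 02 (2013) 092.
\bibitem{Go} A. Goncharov, \emph{Galois symmetries of fundamental groupoids and noncommutative geometry}, Duke Math. J. 128 (2005).
\bibitem{Keilthy} A. Keilthy, \emph{Motivic multiple zeta values and the block filtration}, J. Number Theory 238 (2022), arXiv:2006.03003.
\bibitem{Ko} M. Kontsevich, \emph{Operads and motives in deformation quantization}, Lett. Math. Phys. 48 (1999).
\bibitem{PS} E. Panzer, O. Schnetz, \emph{The Galois coaction on $\phi^4$ periods}, Commun. Number Theory Phys. 11 (2017), arXiv:1603.04289.
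\bibitem{Portner} J.-L. Portner, \emph{Graph integrals, Feynman periods, and single-valued multiple zeta values}, arXiv:2607.25595.
\bibitem{Census} O. Schnetz, \emph{Quantum periods: a census of $\phi^4$-transcendentals}, Commun. Number Theory Phys. 4 (2010), arXiv:0801.2856.
\bibitem{Graphical} O. Schnetz, \emph{Graphical functions and single-valued multiple polylogarithms}, Commun. Number Theory Phys. 8 (2014), arXiv:1302.6445.
\bibitem{Zagier} D. Zagier, \emph{Evaluation of the multiple zeta values $\zeta(2,\ldots,2,3,2,\ldots,2)$}, Ann. of Math. 175 (2012).
\end{thebibliography}

\end{document}
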